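\documentclass{article}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Rar}{R_{\mathrm{around}}}
\newcommand{\Rac}{R_{\mathrm{across}}}

\title{Russo--Seymour--Welsh estimates for passage times and effective resistances under positive association}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

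\begin{abstract}
We study random edge weights on the square lattice whose law is symmetric and positively associated. We prove a Russo--Seymour--Welsh theorem for their passage times, effective resistances and maximal flows: the cost of crossing a rectangle the hard way is comparable, in distribution, to the cost of crossing it the easy way. No moment, mixing or Gaussian assumption is made, and the comparison factor has the optimal order in the aspect ratio. As consequences, ergodic self-dual networks in this class are recurrent, and harmonic functions among i.i.d.\ planar conductances satisfy a H\"older estimate whose exponent and constants do not depend on the law of the conductances.
\end{abstract}

\section{Introduction}
In this paper, we compare the costs of crossing a rectangle in its two directions in a planar random medium. The medium is a random collection $w=(w_e)$ of weights in $(0,\infty)$, indexed by the edges of $\Z^2$. We call $w$ \emph{symmetric} if its law is invariant under the translations, rotations and reflections of $\Z^2$. We call it \emph{positively associated} if any two bounded increasing functions of finitely many weights have nonnegative covariance. Examples with both properties include i.i.d.\ weights with an arbitrary law and, by \cite{Pitt}, increasing functions of symmetric Gaussian fields with nonnegative correlations.

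It is convenient to treat several notions of cost together. Fix $p\in[1,\infty]$ and let $q$ be the conjugate exponent. By a \emph{family} we mean a finite collection $\Gamma$ of finite nonempty sets of edges. For a function $\ell\geq0$ on the edges, write $\ell(\gamma)=\sum_{e\in\gamma}\ell_e$, and define
\begin{equation}\label{Ddef}
D_p(\Gamma)=\sup\Big\{\min_{\gamma\in\Gamma}\ell(\gamma):\ \ell\geq0,\ \|\ell/w\|_p\leq1\Big\},\qquad D_p(\emptyset)=\infty .
\end{equation}
For integers $a,b\geq1$, let $\cC(a,b)$ be the family of paths in $[0,a]\times[1,b]$ joining its left and right sides, and put $D_p(a,b)=D_p(\cC(a,b))$. Three values of $p$ give classical quantities (see \cite{Duffin,ACFP}):
\begin{itemize}
\item $D_\infty(a,b)$ is the left-right first passage time for the edge lengths $w_e$;
\item $D_2(a,b)^2$ is the left-right effective resistance for the edge resistances $w_e^2$;
\item $1/D_1(a,b)$ is the maximal left-right flow for the edge capacities $1/w_e$.
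\end{itemize}
For an integer $\rho\geq1$, the members of $\cC(\rho n,n)$ are \emph{hard} crossings and those of $\cC(n,\rho n)$ are \emph{easy} crossings. Clearly $D_p(n,\rho n)\leq D_p(\rho n,n)$. Our main result reverses this inequality in distribution.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $w$ be symmetric and positively associated, let $p\in[1,\infty]$, let $n,\rho\geq1$ be integers, and set $\psi(t)=(t/(2\rho))^{C\rho}$. Then for every $\lambda>0$,
\begin{align}
\PP\big(D_p(\rho n,n)\leq C\rho\lambda\big)&\geq\psi\Big(\PP\big(D_p(n,\rho n)\leq\lambda\big)\Big),\label{main1}\\
\PP\big(D_p(n,\rho n)\geq\lambda\big)&\geq\psi\Big(\PP\big(D_p(\rho n,n)\geq C\rho\lambda\big)\Big).\label{main2}
\end{align}
\end{thm}

\begin{rmk}
Let $l_{\mathrm{hard}}(t)$ and $l_{\mathrm{easy}}(t)$ be the $t$-quantiles of $D_p(\rho n,n)$ and $D_p(n,\rho n)$. Theorem \ref{main} compares both the low and the high quantiles:
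\[
l_{\mathrm{hard}}(\psi(t))\leq C\rho\, l_{\mathrm{easy}}(t),\qquad l_{\mathrm{hard}}(1-t)\leq C\rho\, l_{\mathrm{easy}}(1-\psi(t)),\qquad 0<t<1 .
\]
The factor $\rho$ is optimal for every $p$, since $D_p(a,b)=a^{1/q}b^{-1/p}$ when $w\equiv1$.
\end{rmk}

\begin{rmk}
The constant does not depend on the law. Hence for $p=\infty$ the theorem extends to weights in $[0,\infty]$, by applying it to $(w\vee\epsilon)\wedge\epsilon^{-1}$ and letting $\epsilon\to0$. Weights in $\{1,\infty\}$ then give a comparison of chemical distances in every symmetric and positively associated bond percolation model.
\end{rmk}

We give two applications to electric networks. Here the edge $e$ has resistance $r_e=w_e^2$. In the \emph{dual network}, the dual edge crossing $e$ has resistance $1/r_e$. The law is \emph{self-dual} if the dual network, shifted by $(1/2,1/2)$, has the same law as the original one. Write $\Lambda_t=[-t,t]^2$. The first application is an analogue for conductances of Harris' theorem \cite{Harris} that self-dual Bernoulli percolation has no infinite cluster.

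\begin{thm}\label{rec}
Let $(r_e)$ be symmetric and positively associated.
\begin{enumerate}
\item If the law is ergodic under translations, then the network is almost surely recurrent or its dual is almost surely recurrent. In particular, an ergodic self-dual network is almost surely recurrent.
\item If the law is self-dual, then for every $N\geq2$ the effective resistance between $0$ and $\partial\Lambda_N$ is at least $c\log N$ with probability at least $c$, where $c>0$ is an absolute constant.
\end{enumerate}
\end{thm}

The second application concerns regularity. A function $f$ on $\Lambda_N\cap\Z^2$ is \emph{harmonic in $\Lambda_N$} if $\sum_{y\sim x}(f(y)-f(x))/r_{xy}=0$ at every vertex $x$ in the interior of $\Lambda_N$. We write $\osc(f,A)$ for the oscillation of $f$ on the vertices of $A$, and
\[
\cE(f,A)=\sum_{xy\subset A}(f(x)-f(y))^2/r_{xy}
\]
for its energy on the edges contained in $A$. The resistances are \emph{$L$-dependent} if their restrictions to any two edge sets at $\ell^\infty$-distance at least $L$ are independent. Thus i.i.d.\ resistances are $1$-dependent.

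\begin{thm}\label{holder}
There are absolute constants $\alpha,C>0$ with the following property. Let $(r_e)$ be symmetric, positively associated and $L$-dependent, and let $N\geq m\geq L\geq1$ be integers. With probability at least $1-C(m/N)^\alpha$, every $f$ harmonic in $\Lambda_N$ satisfies
\[
\osc(f,\Lambda_m)\leq C(m/N)^\alpha\osc(f,\Lambda_N)\quad\text{and}\quad \cE(f,\Lambda_m)\leq C(m/N)^\alpha\cE(f,\Lambda_N).
\]
\end{thm}

\subsection{Background and related work}
Russo \cite{Russo} and Seymour and Welsh \cite{SW} compared hard and easy crossing probabilities in Bernoulli percolation, and such comparisons are now called RSW estimates. Multi-scale proofs for dependent models were found by Bollob\'as and Riordan \cite{BR} and by Tassion \cite{Tassion}. The work closest to ours is that of K\"ohler-Schindler and Tassion \cite{KT}, who proved the RSW estimate for crossing \emph{events} under symmetry and positive association alone. Theorem \ref{main} is the corresponding statement for crossing \emph{costs}, under the same hypotheses. Applying \cite{KT} to the edges with $w_e\leq\lambda$ controls only the largest weight on a crossing. It does not bound the length of that crossing, nor the number of crossings available in parallel.

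The earlier RSW estimates for costs that we know of use special features of the model. The first one for a random metric is due to Ding and Dunlap \cite{DD}. It concerns the exponential of the Gaussian free field at high temperature, and is proved together with an inductive variance bound. Biskup, Ding and Goswami \cite{BDG} proved one for the effective resistance in the exponential of the same field, using an approximate self-duality. Both proofs build on \cite{Tassion}. Dub\'edat and Falconet \cite{DF} introduced a different method, based on the approximate conformal invariance of a Gaussian field. It was used in \cite{DDDF} for the tightness of Liouville first passage percolation, and by Ding and Wang \cite[Proposition~4.1]{DW} for effective resistances on a sufficiently fine mesh. For critical site percolation on the triangular lattice, much more precise information on distances and resistances was obtained in \cite{DMMY}, using spatial independence and arm exponents.

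Theorem \ref{main} needs none of these features. For the network of \cite{DW}, for instance, it gives a comparison at every mesh size, with constants independent of the temperature; the level of the quantile then changes polynomially rather than by a constant factor. On the other hand, we require exact symmetry, so the theorem does not directly cover the fields with boundary conditions in \cite{DD,BDG}.

A stationary network on $\Z^2$ is recurrent when the conductances have finite mean, and Berger \cite{Berger} extended this to Cauchy tails. Theorem \ref{rec} makes no assumption on the tails.

For deterministic elliptic equations in the plane, the best H\"older exponent tends to zero as the ellipticity contrast grows \cite{PS}. In random media much stronger regularity is known, but with constants, or beyond length scales, that depend on the law; see \cite{Barlow,MO,AD}, and \cite{AK} for the dependence on the contrast. The point of Theorem \ref{holder} is its uniformity. For i.i.d.\ conductances it holds from the lattice scale on, however strong the disorder.

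\subsection{Outline}
The main step is a deterministic inequality. Its proof borrows a central idea of \cite{KT}. If hard crossings are unavailable over a range of scales, then long paths are forced to visit prescribed small boxes. They can then be joined at the largest scale where hard crossings are available.

Two requirements arise for costs. First, each gluing adds to the cost, so no loss may accumulate over the unboundedly many intermediate scales. Second, nothing is assumed about the costs at those scales. We meet the first requirement by an induction upwards in scale, in which the bound at each scale involves only paths of that scale. We meet the second by an induction downwards in the size of the small box. Paths are classified by their bounding boxes, and the only topology needed is that transversal crossings of a rectangle intersect.

In \textbf{Section \ref{sec2}}, we record the series, parallel and duality laws for $D_p$.

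In \textbf{Section \ref{sec3}}, we prove that every symmetric function of path families which obeys a series law and a parallel law gives comparable values to hard and easy crossings.

In \textbf{Section \ref{sec4}}, we combine the cost of a family and the probability of achieving that cost into one function of this kind, and deduce Theorem \ref{main}.

In \textbf{Section \ref{sec5}}, we estimate resistances around and across annuli, and prove Theorems \ref{rec} and \ref{holder}.

\subsection*{Convention on constants}
All constants are absolute. The letters $C,c$ may take a different value at each occurrence, while $C_0,C_1,K,\kappa,\theta$ stay fixed once introduced.

\section{Preliminaries on families of paths}\label{sec2}
A \emph{path} is a self-avoiding nearest-neighbor path with at least one edge. We regard it as a set of edges or as a subset of the plane. We say that families $\Gamma_1,\dots,\Gamma_k$ \emph{yield} $\Gamma$ if, for every choice of $\gamma_i\in\Gamma_i$, the union $\gamma_1\cup\dots\cup\gamma_k$ contains a member of $\Gamma$. A \emph{copy} of a family is its image under a lattice symmetry.

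Call $\ell\geq0$ \emph{admissible} for $\Gamma$ if $\ell(\gamma)\geq1$ for all $\gamma\in\Gamma$. By homogeneity, \eqref{Ddef} is equivalent to
\begin{equation}\label{mod}
1/D_p(\Gamma)=\min\{\|\ell/w\|_p:\ \ell\text{ is admissible for }\Gamma\}.
\end{equation}
Note that $D_p(\Gamma)$ is an increasing function of finitely many weights. The facts in this section are essentially known, and we include their short proofs.

\subsection{Series and parallel laws}
\begin{lem}\label{sp}
Let $\Gamma,\Gamma_1,\dots,\Gamma_k$ be families.
\begin{enumerate}
\item If $\Gamma_1,\dots,\Gamma_k$ yield $\Gamma$, then $D_p(\Gamma)\leq\sum_iD_p(\Gamma_i)$.
\item If every member of $\Gamma$ contains a member of $\bigcup_i\Gamma_i$, then $\min_iD_p(\Gamma_i)\leq k^{1/p}D_p(\Gamma)$.
\end{enumerate}
\end{lem}
\begin{proof}
In the first case, $\min_{\Gamma}\ell(\gamma)\leq\sum_i\min_{\Gamma_i}\ell(\gamma)$ for every $\ell\geq0$. In the second, let $\ell_i$ attain the minimum in \eqref{mod} for $\Gamma_i$. Then $\ell=\max_i\ell_i$ is admissible for $\Gamma$, and $\|\ell/w\|_p\leq k^{1/p}\max_i\|\ell_i/w\|_p$.
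\end{proof}

\subsection{Duality}
Give the dual edge $e^*$ crossing $e$ the weight $w^*_{e^*}=1/w_e$, and let $D^*_q$ be defined by \eqref{Ddef} from $w^*$. If $w$ is symmetric and positively associated, then so is $w^*$. Let $\cC^*(a,b)$ be the family of dual paths in $[\frac12,a-\frac12]\times[\frac12,b+\frac12]$ joining its top and bottom. It is congruent to $\cC(b,a)$. We use the standard fact that a set of edges shares an edge with every member of $\cC(a,b)$ if and only if its dual contains a member of $\cC^*(a,b)$. The next lemma is a case of the blocking duality of \cite{ACFP}.

\begin{lem}\label{dual}
We have $D_p(\cC(a,b))\,D_q^*(\cC^*(a,b))=1$.
\end{lem}
\begin{proof}
For a probability measure $\mu$ on $\cC^*(a,b)$, let $m^\mu_e$ be the $\mu$-probability that the path uses $e^*$. The minimax theorem gives
\[
D^*_q(\cC^*(a,b))=\max_{\sigma\geq0,\ \|\sigma\|_q\leq1}\ \min_\mu\sum_e\frac{\sigma_em^\mu_e}{w_e}=\min_\mu\|m^\mu/w\|_p .
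\]
Every $m^\mu$ is admissible for $\cC(a,b)$. By \eqref{mod}, it remains to show that every admissible $\ell$ dominates some $m^\mu$. Let $d$ be the $\ell$-distance from the left side, inside the rectangle, and let $\tau$ be uniform in $(0,1)$. Each member of $\cC(a,b)$ uses an edge $xy$ with $d(x)\leq\tau<d(y)$. So the duals of these edges contain a member of $\cC^*(a,b)$. Choose one by a fixed rule and let $\mu$ be its law. Then $m^\mu_{xy}\leq|d(x)-d(y)|\leq\ell_{xy}$ for the edges of the rectangle, and $m^\mu$ vanishes elsewhere.
\end{proof}

Duality improves the series law for rectangle crossings. For $p=2$, the following lemma is a special case of the gluing inequality in \cite[Proposition~2.6]{DW}, and its proof uses the same observation about cut sets.

\begin{lem}\label{sharp}
Suppose that each of $\Gamma,\Gamma_1,\dots,\Gamma_k$ is a copy of some $\cC(a,b)$, and that $\Gamma_1,\dots,\Gamma_k$ yield $\Gamma$. Then $D_p(\Gamma)\leq k^{1/q}\max_iD_p(\Gamma_i)$.
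\end{lem}
\begin{proof}
Let $\Gamma^*,\Gamma_i^*$ be the corresponding dual families. Suppose that some $\gamma^*\in\Gamma^*$ contains no member of any $\Gamma_i^*$. Then each $\Gamma_i$ has a member which does not cross $\gamma^*$, and hence so does $\Gamma$. This is impossible. Lemma \ref{sp}(2) therefore gives $\min_iD_q^*(\Gamma^*_i)\leq k^{1/q}D_q^*(\Gamma^*)$, and we conclude by Lemma \ref{dual}.
\end{proof}

\section{A deterministic Russo--Seymour--Welsh estimate}\label{sec3}
There is no randomness in this section.

\begin{defi}
A \emph{cost function} assigns a value $F(\Gamma)\in[0,\infty]$ to every finite family $\Gamma$ of paths, with $F(\emptyset)=\infty$, so that the following hold.
\begin{enumerate}
\item[\textup{(F1)}] Copies of a family have the same cost.
\item[\textup{(F2)}] If $\Gamma_1,\dots,\Gamma_k$ yield $\Gamma$, then $F(\Gamma)\leq\sum_iF(\Gamma_i)$.
\item[\textup{(F3)}] For all $\Gamma_1,\dots,\Gamma_k$, we have $\min_iF(\Gamma_i)\leq kF(\Gamma_1\cup\dots\cup\Gamma_k)$.
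\end{enumerate}
\end{defi}

We use (F1), and (F2) with $k=1$, without further mention. Our goal is the following estimate.

\begin{thm}\label{det}
There is an integer $C_0$ such that $F(\cC(3n,n))\leq C_0F(\cC(n,3n))$ for every cost function $F$ and every $n\geq1$.
\end{thm}

In \textbf{Section \ref{sub31}} we define three kinds of families at each scale. In \textbf{Section \ref{sub32}} we show that long paths visit a small box unless hard crossings are cheap. In \textbf{Section \ref{sub33}} we join paths which visit the same box. In \textbf{Section \ref{sub34}} we run the two inductions.

\subsection{Three kinds of families}\label{sub31}
The \emph{width} and \emph{height} of a path are those of its bounding box, and its \emph{size} is the larger of the two. Extending a path by one edge increases its size by at most one. Hence:
\begin{equation}\label{subpath}
\begin{gathered}
\text{if $v$ is a vertex of a path $P$ and $1\leq d\leq\operatorname{size}(P)$ is an integer,}\\
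\text{then $P$ has a sub-path of size exactly $d$ containing $v$.}
\end{gathered}
\end{equation}
For $j\geq0$, put $s_j=100^j$ and $G_j=\Lambda_{s_j-1}$. In particular $G_0=\{0\}$. For $0\leq i\leq j$ and $x\in\Z$, we consider the following families.
\begin{itemize}
\item $\cA_j$ consists of the paths in $\Lambda_{300s_j}$ of size $101s_j$.
\item $\cL_j$ consists of the paths in $\Lambda_{100s_j}$ whose width and height differ by at least $4s_j$.
\item $\cU_{i,j}(x)$ consists of the paths in the rectangle $[x,x+110s_j]\times[-100s_j,100s_j]$ which meet both $G_i$ and the top side of the rectangle.
\end{itemize}
Let $\cU'_{i,j}(x)$ be the reflection of $\cU_{i,j}(x)$ in the horizontal axis. Its paths lie in the same rectangle, and they meet $G_i$ and the bottom side. Fix a cost function $F$ and set
\[
a_j=F(\cA_j),\qquad h_j=F(\cL_j),\qquad u_{i,j}=\min_{x\in\Z}F(\cU_{i,j}(x)).
\]
The minimum exists because $\cU_{i,j}(x)$ is empty for all but finitely many $x$. The number $a_j$ plays the role of the easy crossing cost. The next lemma, a standard gluing argument, shows that $h_j$ controls hard crossings.

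\begin{lem}\label{glue}
For $j\geq0$ and $k\geq1$, the family of left-right crossings of $[0,ks_j]\times[0,200s_j]$ has cost at most $Ckh_j$.
\end{lem}
\begin{proof}
Write $s=s_j$. Consider a path in $\cL_j$ with height $d$ and width at least $d+4s$, and let $l=\lfloor d/s\rfloor+2$. Then $2\leq l\leq198$. The vertical range of the path is contained in an interval of length $ls$ with endpoints in $s\Z$. Its horizontal range contains an interval of length $(l+1)s\leq d+3s$ with endpoints in $s\Z$. So the path contains a crossing, in the long direction, of an $(l+1)s\times ls$ rectangle with corners in $s\Z^2$. The same holds, with the coordinates exchanged, for the other paths in $\cL_j$.

Only a bounded number of rectangles arise in this way. By (F3), there is some $l\leq198$ for which the long crossings of an $(l+1)s\times ls$ rectangle have cost at most $Ch_j$.

Take a left-right crossing of $[ts,(t+l+1)s]\times[0,ls]$ for each $0\leq t\leq k$. Take also a top-bottom crossing of the square $[ts,(t+l)s]\times[0,ls]$ for each $1\leq t\leq k$. Each of these $2k+1$ families has cost at most $Ch_j$. The vertical crossing with index $t$ meets the horizontal ones with indices $t-1$ and $t$. So their union contains a left-right crossing of $[0,ks]\times[0,ls]$, and (F2) finishes the proof.
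\end{proof}

\subsection{Forcing a visit to a small box}\label{sub32}
The following proposition is the core of the argument. Note that the right-hand side of \eqref{alt2} does not involve $u_{i,j}$. This is why no loss accumulates from one scale to the next.

\begin{prop}\label{step}
There is a constant $C_1\geq1$ such that $u_{j,j}\leq C_1a_j$ for all $j\geq0$, and such that for all $0\leq i\leq j$ at least one of the following holds:
\begin{align}
h_j&\leq C_1a_{j+1}+2u_{i,j},\label{alt1}\\
u_{i,j+1}&\leq C_1a_{j+1}.\label{alt2}
\end{align}
\end{prop}

Let $\cA_j^\uparrow$ consist of the paths in $\cA_j$ of height $101s_j$. Since $\cA_j$ is the union of $\cA_j^\uparrow$ and its rotation by $\pi/2$, (F3) gives $F(\cA_j^\uparrow)\leq2a_j$. For each $P\in\cA_j^\uparrow$, choose a lowest vertex $v(P)$, and choose $t(P)\in s_j\Z\cap[-300s_j,300s_j]$ such that
\[
P\subset[t(P),t(P)+102s_j]\times\mathbb R .
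\]
Subscripts $1,2$ will denote the coordinates of a point.

\begin{lem}\label{trim}
Let $i\leq j$, $P\in\cA_j^\uparrow$ and $g\in\Z^2$. Suppose that $|g_2-v(P)_2|\leq s_j$ and that $P$ meets $g+G_i$. Then $P-g$ contains a member of $\cU_{i,j}(t(P)-g_1)$.
\end{lem}
\begin{proof}
The path $P-g$ stays at or above level $-s_j$, reaches level $100s_j$, and has a vertex in $G_i$. Follow it from that vertex towards a highest vertex, and stop at the first visit to level $100s_j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{step}]
For $P\in\cA_j^\uparrow$, let $g\in s_j\Z^2$ be the point with $v(P)-g\in[0,s_j-1]^2\subset G_j$. Partition $\cA_j^\uparrow$ according to the pair $(g,t(P))$, which takes at most $601^3$ values. By (F3), some class has cost at most $Ca_j$. Lemma \ref{trim} then gives $u_{j,j}\leq Ca_j$.

We now prove the alternative. Write $s=s_j$, and let $x$ attain the minimum in the definition of $u_{i,j}$. For each $P\in\cA^\uparrow_{j+1}$, use \eqref{subpath} to choose a sub-path $Q$ of size $150s$ containing $v(P)$. Choose $z\in s\Z^2$ within $\ell^\infty$-distance $s/2$ of the center of the bounding box of $Q$. Then
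\begin{equation}\label{Qin}
Q\subset z+\Lambda_{76s}.
\end{equation}
Define
\[
g=(z_1-55s-x,\ z_2),\qquad V=z+[-55s,55s]\times[-100s,100s].
\]
The paths of $g+\cU_{i,j}(x)$ lie in $V$ and meet both $g+G_i$ and the top of $V$. Those of $g+\cU'_{i,j}(x)$ lie in $V$ and meet both $g+G_i$ and the bottom of $V$.

Partition $\cA^\uparrow_{j+1}$ according to $z$, to $t(P)$, and to whether $Q$ meets $g+G_i$. Since $s_{j+1}=100s$, the number of classes is bounded by an absolute constant. By (F3), some class $\Gamma$ satisfies $F(\Gamma)\leq Ca_{j+1}$. The points $z$ and $g$ are the same for all its members.

\medskip
\noindent\textbf{Case 1: $Q$ meets $g+G_i$ for all $P\in\Gamma$.} By \eqref{Qin}, we have $|g_2-v(P)_2|\leq76s\leq s_{j+1}$. Lemma \ref{trim} at scale $j+1$ gives $u_{i,j+1}\leq F(\Gamma)$, which is \eqref{alt2}.

\medskip
\noindent\textbf{Case 2: $Q$ avoids $g+G_i$ for all $P\in\Gamma$.} We claim that the three families $\Gamma$, $g+\cU_{i,j}(x)$ and $g+\cU'_{i,j}(x)$ yield $z+\cL_j$. By (F2), this gives \eqref{alt1}.

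Let $P,U,U'$ be members of these families. If the width and height of $Q$ differ by at least $4s$, then $Q\in z+\cL_j$ and we are done. Otherwise both exceed $146s$, so the bounding box of $Q$ contains $z+\Lambda_{72s}$. Together with \eqref{Qin}, this shows that $Q$ contains a left-right crossing of $V$.

The union of $U$, $U'$ and the lattice rectangle $V\cap(g+G_i)$ is a connected subgraph of $V$ which meets its top and bottom. It therefore shares a vertex with $Q$. As $Q$ avoids $g+G_i$, it must meet $U$ or $U'$.

Suppose that $Q$ meets $U$. Then $Q\cup U$ contains a path from a lowest vertex of $Q$ to the top of $V$. This path has height at least $172s$, and it lies in $z+[-76s,76s]\times[-100s,100s]$. Its width is thus at most $152s$, so it belongs to $z+\cL_j$. If $Q$ meets $U'$, we use instead a path from a highest vertex of $Q$ to the bottom of $V$. This proves the claim.
\end{proof}

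\subsection{Consequences of a visit}\label{sub33}
Paths which visit $G_i$ provide easy crossings at all intermediate scales, and also at the scale just below $s_i$. That extra scale will drive the downward induction.

\begin{lem}\label{down}
If $0\leq i\leq J$ and $\max(i-1,0)\leq j\leq J-1$, then $a_j\leq u_{i,J}$.
\end{lem}
\begin{proof}
A path in $\cU_{i,J}(x)$ has a vertex $v\in G_i\subset\Lambda_{100s_j}$, and its size is at least $99s_J\geq101s_j$. By \eqref{subpath}, it has a sub-path of size $101s_j$ containing $v$. This sub-path lies in $\Lambda_{201s_j}$, so it belongs to $\cA_j$.
\end{proof}

Two such paths can be joined by hard crossings which surround $G_i$.

\begin{lem}\label{close}
For every $J\geq 0$ we have $h_J\leq2u_{0,J}$, and $h_J\leq2u_{i,J}+Ch_{i-1}$ for $1\leq i\leq J$.
\end{lem}
\begin{proof}
Write $S=s_J$, let $x$ attain the minimum in the definition of $u_{i,J}$, and take $U\in\cU_{i,J}(x)$ and $U'\in\cU'_{i,J}(x)$. If $i=0$, both contain the origin. Their union then contains a top-bottom crossing of $[x,x+110S]\times[-100S,100S]$. Such a crossing belongs to a fixed translate of $\cL_J$, which gives the first bound.

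Let $i\geq1$ and $s=s_i=100s_{i-1}$. Consider the rectangle $[s,3s]\times[-3s,3s]$ and its three rotations about the origin, and take a crossing of each in the long direction. By Lemma \ref{glue} with $k=600$, each of these four families has cost at most $Ch_{i-1}$. The union $O$ of the four crossings is connected. Every path from $\Lambda_s$ to $\partial\Lambda_{3s}$ crosses one of the four rectangles in the short direction, and so meets $O$. In particular, $U$ and $U'$ meet $O$.

Hence $U\cup U'\cup O$ contains a path of height $200S$ in $I\times[-100S,100S]$, where $I=[x,x+110S]\cup[-3S,3S]$. The two intervals overlap because $U$ meets $G_i$, so $I$ is an interval of length at most $116S$. The path therefore belongs to a fixed translate of $\cL_J$, and we apply (F2).
\end{proof}

\subsection{Conclusion}\label{sub34}
\begin{prop}\label{ha}
For every $J\geq0$, we have $h_J\leq Ca_J$.
\end{prop}
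\begin{proof}
We may assume that $a_J<\infty$. Put $T=3C_1^2a_J$. Let $i_0$ be the least index in $\{0,\dots,J\}$ such that
\begin{equation}\label{bad}
h_j>T\quad\text{for all } i_0\leq j\leq J-1 .
\end{equation}
We prove by downward induction on $i$ that
\begin{equation}\label{ind}
u_{i,J}\leq C_1a_J\quad\text{for all } i_0\leq i\leq J .
\end{equation}
For $i=J$ this is part of Proposition \ref{step}. Let $i_0\leq i<J$, and suppose that \eqref{ind} holds for $i+1$. By Lemma \ref{down} and $C_1\geq1$,
\begin{equation}\label{arms}
a_j\leq C_1a_J\quad\text{for all } i\leq j\leq J .
\end{equation}
We now show, by upward induction on $j$, that $u_{i,j}\leq C_1a_j$ for $i\leq j\leq J$. For $j=i$ this is again part of Proposition \ref{step}. If it holds for some $j<J$, then \eqref{arms} and \eqref{bad} give
\[
C_1a_{j+1}+2u_{i,j}\leq3C_1^2a_J=T<h_j .
\]
So \eqref{alt1} fails, and \eqref{alt2} gives the bound for $j+1$. The case $j=J$ is \eqref{ind} for $i$, which completes both inductions.

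Finally we apply Lemma \ref{close} with $i=i_0$. If $i_0=0$, it gives $h_J\leq2C_1a_J$. If $i_0\geq1$, then $h_{i_0-1}\leq T$ by the minimality of $i_0$, and so $h_J\leq2C_1a_J+CT$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{det}]
Suppose first that $n\leq200$. Every member of $\cC(n,3n)$ contains one of the $3n$ edges between the first two columns. By (F3), a family consisting of a single edge has cost at most $600F(\cC(n,3n))$. A straight segment of $3n$ edges is a member of $\cC(3n,n)$, so the claim follows from (F2).

If $n>200$, choose $J$ with $200s_J<n\leq20000s_J$. By \eqref{subpath}, a member of $\cC(n,3n)$ has a sub-path of size $101s_J$ containing its left endpoint. This sub-path belongs to $(0,ks_J)+\cA_J$ for some integer $0\leq k\leq60000$. Hence $a_J\leq CF(\cC(n,3n))$ by (F3).

On the other hand, every left-right crossing of $[0,60000s_J]\times[1,200s_J+1]$ contains a member of $\cC(3n,n)$. So $F(\cC(3n,n))\leq Ch_J$ by Lemma \ref{glue}. Proposition \ref{ha} completes the proof.
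\end{proof}

\section{Russo--Seymour--Welsh estimates for random weights}\label{sec4}
From now on $w$ is symmetric and positively associated. In this section we write $D=D_p$. When families are glued, their costs add and the probabilities multiply. The next lemma follows both effects with a single integer.

\begin{lem}\label{rank}
Fix $\lambda>0$ and $\beta\in(0,1/2]$. With the convention $\min\emptyset=\infty$, the formula
\[
F(\Gamma)=\min\big\{N\in\{1,2,\dots\}:\ \PP(D(\Gamma)\leq N\lambda)\geq\beta^N\big\}
\]
defines a cost function.
\end{lem}
\begin{proof}
We have $F(\emptyset)=\infty$, and (F1) follows from symmetry. For (F2), suppose that $\Gamma_1,\dots,\Gamma_k$ yield $\Gamma$ and that each $N_i=F(\Gamma_i)$ is finite. Put $N=\sum_iN_i$. The events $\{D(\Gamma_i)\leq N_i\lambda\}$ are decreasing. By Lemma \ref{sp}(1) and positive association,
\[
\PP(D(\Gamma)\leq N\lambda)\geq\prod_i\PP(D(\Gamma_i)\leq N_i\lambda)\geq\beta^N .
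\]
For (F3), suppose that $N=F(\Gamma_1\cup\dots\cup\Gamma_k)$ is finite. By Lemma \ref{sp}(2) and a union bound, some $i$ satisfies
\[
\PP(D(\Gamma_i)\leq kN\lambda)\geq\beta^N/k\geq\beta^{kN}.
\]
The last inequality holds because $\beta^{(k-1)N}\leq2^{-(k-1)}\leq1/k$.
\end{proof}

\begin{prop}\label{three}
For all $n\geq1$ and $\lambda>0$,
\[
\PP\big(D(3n,n)\leq C_0\lambda\big)\geq\Big(\tfrac12\,\PP\big(D(n,3n)\leq\lambda\big)\Big)^{C_0}.
\]
\end{prop}
\begin{proof}
We may assume that $\beta=\frac12\PP(D(n,3n)\leq\lambda)$ is positive. The cost function of Lemma \ref{rank} then has $F(\cC(n,3n))=1$. Theorem \ref{det} gives $F(\cC(3n,n))\leq C_0$, which implies the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $t=\PP(D(n,\rho n)\leq\lambda)$. A member of $\cC(n,\rho n)$ has its left endpoint at a level in $((k-1)n,kn]$ for some $1\leq k\leq\rho$. If it stays at levels in $((k-2)n,(k+1)n]$, then it belongs to a translate of $\cC(n,3n)$. Otherwise it contains a top-bottom crossing of $[0,n]\times[kn,(k+1)n]$ or of $[0,n]\times[(k-2)n,(k-1)n]$. The crossings of either square belong to a rotated copy of $\cC(n,3n)$. Altogether we need $3\rho$ copies of $\cC(n,3n)$. Lemma \ref{sp}(2) and a union bound give
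\[
\PP\big(D(n,3n)\leq(3\rho)^{1/p}\lambda\big)\geq t/(3\rho).
\]
By Proposition \ref{three}, it follows that
\begin{equation}\label{piece}
\PP\big(D(3n,n)\leq C_0(3\rho)^{1/p}\lambda\big)\geq(t/(6\rho))^{C_0}.
\end{equation}

Next consider the left-right crossings of $[kn,(k+3)n]\times[1,n]$ for $0\leq k<\rho$, and the top-bottom crossings of $[kn+1,(k+1)n]\times[0,3n]$ for $1\leq k<\rho$. These are fewer than $2\rho$ copies of $\cC(3n,n)$. As in the proof of Lemma \ref{glue}, they yield $\cC(\rho n,n)$. Note that $(2\rho)^{1/q}(3\rho)^{1/p}\leq3\rho$. So Lemma \ref{sharp}, positive association and \eqref{piece} give
\[
\PP\big(D(\rho n,n)\leq3C_0\rho\lambda\big)\geq(t/(6\rho))^{2C_0\rho}\geq(t/(2\rho))^{6C_0\rho}.
\]
This proves \eqref{main1} with $C=6C_0$.

By Lemma \ref{dual} and symmetry, $D_p(a,b)$ has the same law as $1/D^*_q(b,a)$. Thus \eqref{main2} is \eqref{main1} for the weights $w^*$, the exponent $q$ and the threshold $1/(C\rho\lambda)$.
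\end{proof}

\section{Recurrence and regularity for random networks}\label{sec5}
We now take $p=2$ and $r_e=w_e^2$, and write $R(a,b)=D_2(a,b)^2$. In \textbf{Section \ref{sub51}} we pass from rectangles to annuli. In \textbf{Sections \ref{sub52}} and \textbf{\ref{sub53}} we prove Theorems \ref{rec} and \ref{holder}.

\subsection{Resistances around and across annuli}\label{sub51}
Let $n\geq1$ and $t\in\{n,3n,5n\}$. Let $A(t,n)$ be the closed annulus between $\partial\Lambda_t$ and $\partial\Lambda_{t+n}$. It is the union of the rectangle $[t,t+n]\times[-t-n,t+n]$ and its three rotations. A \emph{ring} is the union of four paths, one crossing each rectangle in the long direction. As in Lemma \ref{close}, a ring is connected and meets every path from $\Lambda_t$ to $\partial\Lambda_{t+n}$.

Let $\Rar(t,n)$ be the value of $D_2^2$ on the family of rings. Let $\Rac(t,n)$ be its value on the family of paths which cross one of the four rectangles in the short direction. Both depend only on the edges in $A(t,n)$.

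\begin{lem}\label{ann}
There are constants $K\geq1$ and $\kappa>0$ such that the following hold for all $\lambda>0$.
\begin{enumerate}
\item If $\PP(R(n,n)\leq\lambda)\geq1/2$, then $\PP(\Rar(t,n)\leq K\lambda)\geq\kappa$.
\item If $\PP(R(n,n)\geq\lambda)\geq1/2$, then $\PP(\Rac(t,n)\geq\lambda/K)\geq\kappa$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $R(n,13n)\leq R(n,n)\leq R(13n,n)$. For each of the four rectangles, a copy of $\cC(13n,n)$ yields its long crossings, and its short crossings belong to a copy of $\cC(n,13n)$.

In the first case, \eqref{main1} with $\rho=13$ gives $\PP(R(13n,n)\leq C\lambda)\geq c$. We intersect four such events, using positive association, and apply Lemma \ref{sp}(1). In the second case, \eqref{main2} gives $\PP(R(n,13n)\geq\lambda/C)\geq c$. We intersect four such events and apply Lemma \ref{sp}(2).
\end{proof}

\begin{lem}\label{cutoff}
There is a function $\eta:\Z^2\to[0,1]$ which equals $1$ on $\Lambda_t$, vanishes outside the interior of $\Lambda_{t+n}$, and has total energy at most $1/\Rac(t,n)$.
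\end{lem}
\begin{proof}
Let $\ell$ attain the minimum in \eqref{mod} for the short crossings, and set $\eta=(1-d)_+$, where $d$ is the $\ell$-distance from $\Lambda_t$. Every path from $\Lambda_t$ to $\partial\Lambda_{t+n}$ contains a short crossing, and $|\eta(x)-\eta(y)|\leq\ell_{xy}$ on every edge.
\end{proof}

\subsection{Recurrence}\label{sub52}
\begin{proof}[Proof of Theorem \ref{rec}]
Let $E_k$ be the event that $\Rac(2^k,2^k)\geq1/K$, and let $X_M$ count the events among $E_0,\dots,E_{M-1}$ that occur. The corresponding functions from Lemma \ref{cutoff} vary on disjoint sets of edges. If $X_M\geq1$, their average has energy at most $K/X_M$. It equals $1$ at the origin and $0$ on $\partial\Lambda_N$ for $N\geq2^M$. By the Dirichlet principle, the effective resistance between $0$ and $\partial\Lambda_N$ is at least $X_M/K$.

By Lemma \ref{dual}, the dual resistance $R^*(n,n)$ has the law of $1/R(n,n)$. Hence for each $n$,
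\begin{equation}\label{half}
\PP(R(n,n)\geq1)\geq1/2\qquad\text{or}\qquad\PP(R^*(n,n)\geq1)\geq1/2 .
\end{equation}
After exchanging the network and its dual if necessary, the first inequality holds for infinitely many $n=2^k$. Lemma \ref{ann}(2) gives $\PP(E_k)\geq\kappa$ for these $k$. So with probability at least $\kappa$, infinitely many $E_k$ occur and the network is recurrent. Recurrence is invariant under translations, and the first claim follows from ergodicity.

If the law is self-dual, then both inequalities in \eqref{half} hold for all $n$, so $\mathbb E X_M\geq\kappa M$. Since $X_M\leq M$, we get $\PP(X_M\geq\kappa M/2)\geq\kappa/2$. Taking $M=\lfloor\log_2N\rfloor$ proves the second claim.
\end{proof}

\begin{rmk}
Positive association cannot be dropped from Theorem \ref{rec}. The uniform spanning tree of $\Z^2$ is symmetric, ergodic, self-dual and one-ended; see \cite[Chapter~10]{LP}. For an edge of the tree or of the dual tree, let $k(\cdot)$ be the number of vertices which it separates from infinity in that tree. Put $r_e=k(e)^{-2}$ on the tree and $r_e=k(e^*)^2$ elsewhere. This network is symmetric, ergodic and self-dual. It is transient, because $k$ increases strictly along the ray from the origin, so that the ray has finite resistance.
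\end{rmk}

\subsection{A H\"older estimate uniform in the law}\label{sub53}
We first prove a deterministic statement. Decay of energy and estimates on hitting probabilities were derived from comparisons of resistances around and across annuli in \cite[Sections~6 and~7]{DW}. Here we use instead the classical logarithmic estimate \cite{Moser} and the hole-filling argument \cite{Widman}.

\begin{lem}\label{decay}
There is a constant $\theta<1$ with the following property. Suppose that
\begin{equation}\label{good}
\Rar(3n,n)\leq K^2\min\{\Rac(n,n),\Rac(5n,n)\}.
\end{equation}
Then every $f$ harmonic in $\Lambda_{8n}$ satisfies $\osc(f,\Lambda_n)\leq\theta\osc(f,\Lambda_{8n})$ and $\cE(f,\Lambda_n)\leq\theta\,\cE(f,\Lambda_{8n})$.
\end{lem}
\begin{proof}
Let $t\in\{n,5n\}$, let $g$ be positive and harmonic in $\Lambda_{t+n}$, and take $\eta$ from Lemma \ref{cutoff}. On each edge $xy$ we have the identity
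\[
(g_x-g_y)\Big(\frac{\eta_x^2}{g_x}-\frac{\eta_y^2}{g_y}\Big)=(\eta_x-\eta_y)^2-g_xg_y\Big(\frac{\eta_x}{g_x}-\frac{\eta_y}{g_y}\Big)^2 .
\]
Divide by $r_{xy}$ and sum over the edges of $\Lambda_{t+n}$. The left-hand side sums to zero, because $g$ is harmonic and $\eta$ vanishes on the boundary. On the edges of $\Lambda_t$, the subtracted term is $(g_x-g_y)^2/(g_xg_y)\geq(\log g_x-\log g_y)^2$. Therefore
\begin{equation}\label{logest}
\cE(\log g,\Lambda_t)\leq1/\Rac(t,n).
\end{equation}

Next, let $\varphi$ be either a harmonic function in $\Lambda_{4n}$ or the logarithm of a positive one. Apply \eqref{Ddef} to the rings of $A(3n,n)$, with $\ell_{xy}$ proportional to $|\varphi(x)-\varphi(y)|$ on the edges of that annulus. We find a ring on which the squared oscillation of $\varphi$ is at most $\Rar(3n,n)\,\cE(\varphi,A(3n,n))$. This ring separates $\Lambda_{3n}$ from $\partial\Lambda_{4n}$, so the maximum principle gives
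\begin{equation}\label{ringest}
\osc(\varphi,\Lambda_{3n})^2\leq\Rar(3n,n)\,\cE(\varphi,A(3n,n)).
\end{equation}

To bound the oscillation, take $g=f-\min_{\Lambda_{8n}}f+\epsilon$ with $\epsilon>0$. Combining \eqref{ringest}, \eqref{logest} with $t=5n$, and \eqref{good}, we get $\osc(\log g,\Lambda_{3n})\leq K$. Hence
\[
\osc(f,\Lambda_{3n})\leq(1-e^{-K})\max_{\Lambda_{3n}}g\leq(1-e^{-K})\big(\osc(f,\Lambda_{8n})+\epsilon\big),
\]
and we let $\epsilon\to0$.

To bound the energy, let $\omega=\osc(f,\Lambda_{2n})$, which we may assume to be positive. The function $g=f-\min_{\Lambda_{2n}}f+\omega$ takes values in $[\omega,2\omega]$ on $\Lambda_{2n}$. By \eqref{logest} with $t=n$, then \eqref{ringest} and \eqref{good},
\[
\cE(f,\Lambda_n)\leq4\omega^2\cE(\log g,\Lambda_n)\leq\frac{4\omega^2}{\Rac(n,n)}\leq4K^2\cE(f,A(3n,n))\leq4K^2\big(\cE(f,\Lambda_{8n})-\cE(f,\Lambda_n)\big).
\]
The lemma follows with $\theta=\max\{1-e^{-K},\,4K^2/(1+4K^2)\}$.
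\end{proof}

\begin{proof}[Proof of Theorem \ref{holder}]
Let $n\geq L$, and let $\lambda$ be a median of $R(n,n)$. By Lemma \ref{ann}, each of the events
\[
\{\Rac(n,n)\geq\lambda/K\},\qquad\{\Rar(3n,n)\leq K\lambda\},\qquad\{\Rac(5n,n)\geq\lambda/K\}
\]
has probability at least $\kappa$. The three annuli are at mutual distance at least $n\geq L$, so these events are independent. Hence \eqref{good} holds with probability at least $\kappa^3$. The value of the median, which may vary with $n$, plays no further role.

Let $M=\lfloor\log_8(N/m)\rfloor$, and consider the scales $n=8^km$ for $0\leq k<M$. The event \eqref{good} depends only on the edges between $\partial\Lambda_n$ and $\partial\Lambda_{6n}$, so the events at these scales are independent. By the Chernoff bound, at least $\kappa^3M/2$ of them occur, except with probability at most $e^{-\kappa^3M/8}$. In that case, Lemma \ref{decay} and monotonicity in the box give
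\[
\osc(f,\Lambda_m)\leq\theta^{\kappa^3M/2}\osc(f,\Lambda_N),\qquad\cE(f,\Lambda_m)\leq\theta^{\kappa^3M/2}\cE(f,\Lambda_N)
\]
for every $f$ harmonic in $\Lambda_N$. Since $M>\log_8(N/m)-1$, the theorem follows.
\end{proof}

\end{document}
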